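\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\arabic*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{set}[thm]{Setting}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\tr}{tr}
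\DeclareMathOperator{\Ric}{Ric}

\title[Positive Scalar Curvature on Foliations: Existence]{Positive Scalar Curvature on Foliations:\\ Existence in Codimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed simply connected manifold of dimension at least seven carries a smooth codimension-one foliation with positive leafwise scalar curvature if and only if its Euler characteristic vanishes and it admits a metric of positive scalar curvature. Every hyperplane field is then homotopic to such a foliation. This gives a converse to a theorem of Zhang and a foliated version of the Gromov--Lawson--Stolz classification. For an arbitrary fundamental group, we construct such foliations on spin and on oriented totally nonspin manifolds whenever the Euler characteristic and the fundamental class in the classifying space vanish. The foliations are small perturbations of the level sets of functions whose critical sets are circles.
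\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Starting with Connes \cite{Co86}, many obstructions to positive scalar curvature have been carried over from manifolds to foliations; see \cite{Zh17,BH19,Gr23} and the recent quantitative results \cite{Ch26,CS26}. Much less is known about how to construct foliations whose leaves have positive scalar curvature.

All foliations and metrics in this paper are $C^\infty$, and ``psc'' stands for positive scalar curvature. An integrable subbundle $F\subseteq TM$ is a \emph{psc foliation} if it has a metric whose leafwise scalar curvature $k^F$ is positive. We first recall a question that has guided the subject.

\begin{prob}[{cf.\ \cite[Prob.~1.9]{Ch26}}]\label{prob}
If a closed manifold carries a psc foliation, does it carry a psc metric?
\end{prob}

For a closed spin $n$-manifold $M$, let $\alpha(M)\in KO_n$ be the index of its Dirac operator. The following is known for simply connected manifolds.

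\begin{thm}\label{known}
Let $M$ be a closed simply connected manifold of dimension $\ge5$.
\begin{enumerate}
\item \textup{(Gromov--Lawson \cite{GL80}, Stolz \cite{St92})} $M$ has a psc metric if and only if it is nonspin or it is spin with $\alpha(M)=0$.
\item \textup{(Zhang \cite[Cor.~0.4]{Zh17})} If $M$ has a psc foliation, then it has a psc metric.
\end{enumerate}
\end{thm}

Part (1) is a classification, while (2) is only an obstruction. Without curvature conditions, Thurston \cite{Th76} proved that a closed connected manifold has a codimension-one foliation exactly when its Euler characteristic vanishes. Psc foliations can be obtained from fiber bundles, group actions, products and Reeb components, but we know of no earlier existence theorem for them comparable to (1) or to Thurston's theorem.

Our main theorem supplies one.

\begin{thm}\label{main}
For a closed simply connected manifold $M$ of dimension $n\ge7$, the following are equivalent:
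\begin{enumerate}
\item $M$ has a psc foliation of codimension one;
\item $\chi(M)=0$ and $M$ has a psc metric;
\item $\chi(M)=0$, and $M$ is nonspin or is spin with $\alpha(M)=0$.
\end{enumerate}
If they hold, every hyperplane field on $M$ is homotopic to a psc foliation.
\end{thm}

The existence statement holds for all fundamental groups in the following form. A manifold is \emph{totally nonspin} if its universal cover is nonspin.

\begin{thm}\label{general}
Let $M$ be a closed, connected, oriented manifold of dimension $n\ge7$ with $\chi(M)=0$, and let $u\colon M\to B\pi$ classify its universal cover. Suppose that either
\begin{enumerate}
\item $M$ is spin and $u_*[M]=0$ in $ko_n(B\pi)$, or
\item $M$ is totally nonspin and $u_*[M]=0$ in $H_n(B\pi;\Z)$.
\end{enumerate}
Then $M$ has a cooriented psc foliation of codimension one. In the complement of finitely many compact leaves, it is defined by a closed $1$-form.
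\end{thm}

Conditions (1) and (2) are the standard sufficient conditions for a psc metric on $M$, due to Stolz and Jung; see \cite{RS01,Fu13}. Where they are also necessary, we obtain a converse to Problem~\ref{prob}.

\begin{cor}\label{converse}
Let $M$ be a closed, connected, oriented psc manifold of dimension $n\ge7$ with fundamental group $\pi$. Suppose that either
\begin{enumerate}
\item $M$ is spin and the assembly map $ko_n(B\pi)\to KO_n(C_r^*\pi)$ is injective (for example, $\pi$ is free, free abelian or an orientable surface group), or
\item $M$ is totally nonspin and $H_n(B\pi;\Z)$ is torsion-free.
\end{enumerate}
Then $M$ has a psc foliation of codimension one if and only if $\chi(M)=0$.
\end{cor}

Part (2) uses the rational inessentiality theorem of the preprint \cite{OAI26}. Nothing else in this paper depends on it.

\subsubsection*{(I) The vanishing theorems of Connes and Zhang are optimal}

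By Theorem~\ref{main}, every odd-dimensional standard sphere of dimension $\ge7$ has a psc foliation of codimension one. So does every closed simply connected manifold of odd dimension $n\ge7$ with $n\not\equiv1\pmod 8$.

A spin bordism class of dimension $n\ge7$ with even Euler characteristic has a simply connected representative with $\chi=0$, obtained by surgery and connected sums with products of spheres. Hence the class contains a manifold with a codimension-one psc foliation if and only if its $\alpha$-invariant vanishes. In particular, in codimension one there is no vanishing theorem for any Pontryagin number other than the multiples of $\widehat A$. For example, the connected sum of two copies of $\HP^2$ and two copies of $S^3\times S^5$ has such a foliation and has signature $2$.

\subsubsection*{(II) The method}

The surgery argument of \cite{GL80} does not apply directly. The surgery spheres need not be transverse to the leaves, and the intermediate manifolds may have no foliation at all. We work instead with functions whose level sets have psc and whose Hessians satisfy an open convexity condition at the critical points.

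Suppose that the critical set of such a function consists of circles, each homologically nontrivial in a slab around its level. Then a small tilt turns the level sets into a psc foliation (Proposition~\ref{tilt}). The tilt itself is a form of Reeb's turbulization; compare \cite{Me17}. Functions with critical circles come from Asimov's round handles \cite{As75}.

The main point is to make every circle homologically nontrivial in its slab, even when $M$ is simply connected, while keeping psc on all levels. This is done in Section~\ref{s:round} by repeatedly creating and killing loops. To keep track of the metrics we rely on Frenck's bordism invariance of the Gromov--Lawson construction \cite{Fr22}. Thurston's theorem is not used.

\subsubsection*{(III) Leafwise band width and the remaining cases}

The Leafwise Band Width Conjecture of Chen \cite[Conj.~1.8\,(2)]{Ch26} predicts a sharp width bound for bands over a foliation that is not psc. Theorem~\ref{main} gives a version up to homotopy. Let $F_0$ be a codimension-one foliation of a closed simply connected manifold $N^n$, where $n\ge7$ and $n\not\equiv1,2\pmod8$. If $F_0$ is not homotopic, as a hyperplane field, to a psc foliation, then $N$ is spin and $\widehat A(N)\ne0$. So by \cite[Cor.~1.5]{Ch26}, every metric with $k^F\ge n(n-1)$ on the product foliation of $N\times[-1,1]$ has leafwise width less than $2\pi/n$.

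Some bound on the dimension is needed in Theorem~\ref{main}: by the theorems of Bonnet--Myers and Reeb, $S^3$ has no psc foliation of codimension one. We do not settle dimensions $5$ and $6$, higher codimension, or Corollary~\ref{converse} for arbitrary fundamental groups.

\medskip
\noindent{\bf Organization of the paper.}
Section~\ref{s:pos} introduces positive pairs and turns them into foliations. Section~\ref{s:surg} relates them to the surgery map. Section~\ref{s:round} proves a bordism criterion for the existence of psc foliations, and Section~\ref{s:gen} verifies it and proves the results above. A local computation is given in Appendix~\ref{app}.

\section{Functions with Level Sets of Positive Scalar Curvature}\label{s:pos}

We define positive pairs in Section~\ref{ss:pairs} and tilt them to foliations in Section~\ref{ss:tilt}. Section~\ref{ss:thin} provides the local models.

\medskip
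\noindent{\bf Notation Conventions.}
Scalar curvature is denoted by $k$. A cobordism $Y\colon L_0\leadsto L_1$ is compact, and either end may be empty. The reversed cobordism is $\overline Y$. For a closed manifold $L$, we write $\cP(L)$ for the set of isotopy classes of psc metrics on $L$; the set $\cP(\varnothing)$ has one element.

\subsection{Positive Pairs}\label{ss:pairs}

For a symmetric bilinear form $B$ on a Euclidean space, put $\sigma(B)=(\tr B)^2-|B|^2$, where $|B|$ is the Hilbert--Schmidt norm. Define the open convex cone
\[
\cC=\bigl\{B:\ \tr(B|_H)>\bigl|B|_H\bigr|\text{ for every hyperplane }H\bigr\}.
\]
Thus $\sigma(B|_H)>0$ for all $B\in\pm\cC$ and all $H$.

An orthogonal projection of rank $b\ge3$ lies in $\cC$, since its restriction to $H$ is nonnegative and has the eigenvalue $1$ at least twice. Conversely, every $B\in\cC$ has at least three positive eigenvalues. Otherwise take $H$ orthogonal to a top eigenvector; then $B|_H$ has at most one positive eigenvalue, so its trace is at most its norm.

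Let $\omega$ be a $1$-form on $(Y,g)$ with $\omega\wedge d\omega=0$. Where $\omega\ne0$, the Gauss equation gives the scalar curvature of the leaves of $\ker\omega$ as
\begin{equation}\label{gauss}
k^{\ker\omega}=k_g-2\Ric_g(\nu,\nu)+\frac{\sigma(\nabla\omega|_{\ker\omega})}{|\omega|^2},
\end{equation}
where $\nu$ is the unit normal.

\begin{defn}\label{pair}
A \emph{positive pair} on $Y\colon L_0\leadsto L_1$ consists of a metric $g$ and a smooth function $f\colon Y\to[t_0,t_1]$, having $L_i=f^{-1}(t_i)$ as regular level sets, such that:
\begin{enumerate}
\item the level sets of $f$ have psc at all regular points of $f$;
\item at each critical point, $\nabla^2f\in\cC$ (\emph{type $+$}) or $-\nabla^2f\in\cC$ (\emph{type $-$}).
\end{enumerate}
We say that the pair goes from $[g|_{L_0}]\in\cP(L_0)$ to $[g|_{L_1}]\in\cP(L_1)$.
\end{defn}

Critical points may be degenerate, and $g$ need not have psc. The pair $(g,-f)$ is positive on $\overline Y$. Away from the critical set, the definition involves only the metrics on the level sets. Hence a pair ending at $\kappa\in\cP(L)$ can be glued to a pair starting at $\kappa$, by inserting a cylinder whose levels trace an isotopy.

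\begin{lem}\label{open}
Let $(g,f)$ be a positive pair, and let $\omega$ be sufficiently $C^1$-close to $df$, with $\omega\wedge d\omega=0$. Then $k^{\ker\omega}>0$ wherever $\omega\ne0$. Moreover, $(g,f)$ remains positive under $C^2$-small perturbations of $f$ in the interior, and no new type of critical point appears.
\end{lem}

\begin{proof}
Let $C>0$ bound the first two terms of \eqref{gauss} in absolute value. There are $c>0$ and a neighborhood $U$ of the critical set on whose closure $\nabla^2f\in\pm\cC$, $\sigma(\nabla^2f|_H)\ge2c$ for all $H$, and $|df|^2\le c/(2C)$. For $\omega$ close to $df$, the last term of \eqref{gauss} exceeds $C$ on $U$. On the compact set $Y\setminus U$ we have $df\ne0$, and \eqref{gauss} depends continuously on the $1$-jet of $\omega$.
\end{proof}

\subsection{Essential Round Handles and Tilting}\label{ss:tilt}

A \emph{round $a$-handle} of dimension $n$ is a copy of $S^1\times D^a\times D^b$, where $a+b=n-1$, attached to $L\times[0,1]$ along an embedding $\varphi\colon S^1\times S^{a-1}\times D^b\to L\times\{1\}$. The resulting cobordism is its \emph{trace}. Let $\theta$ be the coordinate on $S^1$.

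\begin{defn}
A round handle is \emph{essential} if $d\theta$ extends from the handle to a closed $1$-form on the trace. A positive pair is \emph{essential} if regular levels cut $Y$ into traces of essential round handles, on each of which $f$ is critical exactly along the core $S^1\times\{0\}$, and near the core $f$ is a Morse function on $D^a\times D^b$ independent of $\theta$.
\end{defn}

A round $0$-handle is always essential. For $a\ge1$, a round handle is essential if some class in $H^1(L;\R)$ pulls back to $[d\theta]$ under $\varphi$.

\begin{prop}\label{tilt}
Let $M$ be a closed manifold of dimension $n\ge4$ with an essential positive pair. Then $M$ has a cooriented psc foliation of codimension one, defined by a closed $1$-form outside finitely many compact leaves. If $M$ is simply connected, every hyperplane field is homotopic to such a foliation.
\end{prop}

\begin{proof}
Let $Y_i=f^{-1}[t_{i-1},t_i]$ be the traces, and let $\lambda_i$ be a closed extension of $d\theta$ to $Y_i$. Choose a smooth function $u_i$ on $\R$ that is positive on $(t_{i-1},t_i)$ and zero elsewhere. Put
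\begin{equation}\label{omega}
\omega=df+\eps\sum_i u_i(f)\lambda_i .
\end{equation}
This is a smooth form on $M$. In the interior of $Y_i$ the form $\omega/u_i(f)$ is closed, so $\omega\wedge d\omega=0$. Near a critical circle, $\omega(\partial_\theta)=\eps u_i(f)\ne0$. Elsewhere $\omega\ne0$ for small $\eps>0$. By Lemma~\ref{open}, $\ker\omega$ is a psc foliation when $\eps$ is small.

Now let $M$ be simply connected, so that all hyperplane fields are coorientable. Since $H^{n-1}(M;\Z)=0$ and $H^n(M;\pi_n(S^{n-1}))=\Z/2$, there are at most two homotopy classes of nowhere vanishing $1$-forms. We show that both occur.

The first trace is a round $0$-handle. Define $\omega_s$, $-1\le s\le1$, by multiplying its term in \eqref{omega} by $s$. Both $\omega_1$ and $\omega_{-1}$ define psc foliations. The zero set of this homotopy in $M\times[-1,1]$ is the core circle at $s=0$, and it is cut out transversely. The zero set of a generic homotopy between two nowhere vanishing $1$-forms is stably framed, and its class in $\Omega_1^{\mathrm{fr}}=\Z/2$ depends only on the two ends. Here all data near the circle are invariant under rotation of $\theta$. So the circle has the Lie framing, which is the nonzero class. Hence $\omega_1$ and $\omega_{-1}$ are not homotopic through nowhere vanishing forms.
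\end{proof}

\subsection{Thin Hypersurfaces}\label{ss:thin}

For a function $w$ on a compact Riemannian manifold $(V,g_V)$, possibly with boundary, put
\[
\Phi=\tfrac12\bigl(|y|^2-\eps^2w\bigr)\quad\text{on }V\times\R^b,
\qquad Z_\eps(w)=\Phi^{-1}(0).
\]
Case (2) below is a version, allowing singular points, of the known way to close up a psc manifold with a short circle; compare \cite{Wi16}.

\begin{lem}\label{thin}
Let $(g_V,w)$ range over a compact family, and assume that either
\begin{enumerate}
\item $b\ge3$, or
\item $b=2$, $g_V$ has psc, $\Delta w\le0$ where $w\ge0$, and $\Delta w<0$ where $0\le w\le\frac12$.
\end{enumerate}
For all small $\eps>0$, the hypersurface $Z_\eps(w)$ has psc where $d\Phi\ne0$, and $\nabla^2\Phi\in\cC$ at its other points.
\end{lem}

\begin{proof}
We have $|d\Phi|\le C\eps$ on $Z_\eps(w)$, and $B:=\nabla^2\Phi=dy^2-\frac12\eps^2\nabla^2w$. In case (1), $B$ is close to a projection of rank $\ge3$. So $B\in\cC$ and $\sigma(B|_H)\ge1$ for all $H$, and \eqref{gauss} applies.

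In case (2), let $\nu$ be a unit vector whose $V$-component has length $\beta$. Then
\begin{align*}
\sigma(B|_{\nu^\perp})&=\sigma(B)-2(\tr B)B(\nu,\nu)+2|B\nu|^2\\
&=2\beta^2-\eps^2\Delta w+O(\eps^2\beta^2+\eps^4).
\end{align*}
This is positive where $w=0$, and $\tr(B|_{\nu^\perp})\ge1-C\eps^2$. So $B\in\cC$ at the singular points. At the other points, \eqref{gauss} gives
\[
k\ge k_{g_V}-C\beta^2+|d\Phi|^{-2}\bigl(\beta^2-\eps^2\Delta w-C\eps^4\bigr).
\]
For small $\eps$, the two terms containing $\beta$ have nonnegative sum. Where $w\le\frac12$, we have $-\eps^2\Delta w-C\eps^4\ge0$. Where $w\ge\frac12$, we have $|d\Phi|^2\ge\eps^2/2$. In both cases $k\ge k_{g_V}-2C\eps^2>0$.
\end{proof}

\begin{rmk}\label{sweep}
Let $w_t$ be a path of functions as in Lemma~\ref{thin}, with $\partial_tw_t>0$ where $w_t=0$. Then $\bigcup_tZ_\eps(w_t)\times\{t\}$ is a smooth hypersurface of $V\times\R^b\times\R$. The function $t$ on it is critical where $d\Phi=0$, with Hessian a positive multiple of $\nabla^2\Phi$. So conditions (1) and (2) of Definition~\ref{pair} hold, and all critical points have type $+$.
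\end{rmk}

\section{The Surgery Map and Bordism Invariance}\label{s:surg}

From now on $n\ge7$. We recall the surgery map in Section~\ref{ss:smap} and compare it with positive pairs in Section~\ref{ss:compare}. The main result of this section is Proposition~\ref{match}.

\subsection{The Surgery Map}\label{ss:smap}

A \emph{cap} is an $\mathrm O(b)$-invariant metric on $D^b$ with nonnegative sectional curvature that is cylindrical near the boundary. For $b\ge3$, a cap with psc is a \emph{torpedo}.

Let $T\times D^b\subset L$ be a tubular neighborhood of a closed submanifold, where $b\ge3$, and let $g_T$ have nonnegative scalar curvature. By \cite{GL80,Ga87,Che04} (see \cite{EF21}), each class in $\cP(L)$ contains a metric that is the product of $g_T$ and a prescribed torpedo on $T\times D^b$. It is unique up to isotopy through such metrics. If $T$ is a round $S^{a-1}$, we may replace this piece by $D^a\times S^{b-1}$, with the product of a cap and a round metric. This defines a map $\cP(L)\to\cP(L')$ for the surgered manifold $L'$. It does not depend on the radii and the caps.

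An $n$-dimensional cobordism is \emph{admissible} if it has a handle decomposition with all indices at most $n-3$. Composing the above maps along such a decomposition of $Y\colon L_0\leadsto L_1$ gives
\[
\cS(Y)\colon\cP(L_0)\to\cP(L_1).
\]
Let $\mathsf B$ denote $B\Spin\times B\pi$ or $B\SO\times B\pi$. A $\mathsf B$-structure is a spin structure or an orientation, together with a map to $B\pi$. The following theorem builds on work of Walsh \cite{Wal11}.

\begin{thm}[{Frenck \cite[\S3]{Fr22}; see also \cite[\S2]{Fr21}}]\label{frenck}
Let $n\ge7$.
\begin{enumerate}
\item For admissible $Y$, the map $\cS(Y)$ does not depend on the handle decomposition.
\item Let $\Sigma$ be a closed $\mathsf B$-manifold whose structure map $\Sigma\to\mathsf B$ is $2$-connected. Every $n$-dimensional $\mathsf B$-cobordism $X\colon L\leadsto\Sigma$ is $\mathsf B$-bordant relative to its boundary to an admissible one $X'$, and $\cS(X):=\cS(X')$ depends only on the relative bordism class of $X$.
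\end{enumerate}
\end{thm}

For admissible $H\colon\varnothing\leadsto\partial H$, let $\kappa_H\in\cP(\partial H)$ be the value of $\cS(H)$. We write $\bs$ for boundary connected sum, and $\cs$ for the connected sum of manifolds or of psc classes. Thus $\kappa_{H\bs H'}=\kappa_H\cs\kappa_{H'}$.

\subsection{Comparison with Positive Pairs}\label{ss:compare}

\begin{prop}\label{ident}
If a positive pair on $Y$ from $\kappa_0$ to $\kappa_1$ has only critical points of type $+$, then $Y$ is admissible and $\kappa_1=\cS(Y)\kappa_0$.
\end{prop}

The proof is given in Appendix~\ref{app}. For example, put
\[
e_j=S^j\times D^{n-j}\qquad(1\le j\le n-3).
\]
Applying the proposition to the function $|y|^2$ on $e_j$ shows that $\kappa_{e_j}$ is the class of the product of round metrics on $S^j\times S^{n-1-j}$.

\begin{set}\label{model}
On $\R^a$ put $r=|x|$. Fix a smooth radial function $w_0$ that equals $r^2-1$ near $0$, has $w_0'>0$ on $(0,1]$ and $w_0(1)=0$, is concave on $[1,\infty)$, and equals $1$ for $r\ge\frac32$. Fix a metric $h=dr^2+\varrho(r)^2g_{S^{a-1}}$ that is a cap on $\{r\le\frac74\}$, is cylindrical for $1\le r\le\frac74$, and is Euclidean near $\{r\ge2\}$.

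Over $(\{r\le\frac74\},h)$ and for $b\ge3$, the hypersurface $Z_\eps(w_0)$ is a round $S^{a-1}$ times a torpedo, and $Z_\eps(1)$ is a cap times a round $S^{b-1}$.
\end{set}

\begin{prop}\label{cross}
Let $Y$ be the trace of a handle $D^a\times D^b$ or a round handle $S^1\times D^a\times D^b$, with $a\ge1$ and $b\ge3$. For every psc class $\kappa$ on its incoming end, there is a positive pair on $Y$ from $\kappa$ to $\cS(Y)\kappa$. For an essential round handle, the pair is essential.
\end{prop}

\begin{proof}
Let $V$ be $(\{r\le\frac74\},h)$, or its product with $S^1$. Apply Remark~\ref{sweep} to $w_t=(1-t)w_0+t$, $0\le t\le1$. The critical set is $\{x=0,\ y=0,\ t=\frac12\}$. It is transversally nondegenerate, and everything is independent of $\theta$.

Represent $\kappa$ by a metric that equals $Z_\eps(w_0)$ on the attaching region. Since $w_t=1$ near $\partial V$, we can extend all levels by this fixed metric outside the attaching region. This gives a positive pair on $Y$, which ends at $\cS(Y)\kappa$ by Proposition~\ref{ident}.
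\end{proof}

\begin{prop}\label{match}
Let $M$ be a closed $n$-dimensional $\mathsf B$-manifold with $2$-connected structure map. Suppose that $M$ is $\mathsf B$-bordant to a manifold $N$ that has a positive pair. If $M=A\cup_\Sigma\overline{A'}$ with $A,A'\colon\varnothing\leadsto\Sigma$ admissible, then $\kappa_A=\kappa_{A'}$.
\end{prop}

\begin{proof}
The manifold $M$ is obtained from $\Sigma\times[0,1]$ by attaching handles of index $\ge3$, so $\Sigma\to\mathsf B$ is $2$-connected. By Lemma~\ref{open}, we may assume that the function $f$ on $N$ is Morse with distinct critical values. For a regular value $t$, let $\kappa_t$ be the class induced on $L_t=f^{-1}(t)$, and put
\[
X_t=f^{-1}[t,\infty)\sqcup A'\colon L_t\leadsto\Sigma,
\qquad \Psi(t)=\cS(X_t)\kappa_t\in\cP(\Sigma).
\]

Suppose that $Y=f^{-1}[s,t]$ contains one critical point. If it has type $+$, then $X_s=Y\cup X_t$ and Proposition~\ref{ident} give
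\[
\Psi(s)=\cS(X_t)\cS(Y)\kappa_s=\Psi(t).
\]
If it has type $-$, then $\overline Y$ is admissible. The double $\overline Y\cup Y$ is bordant to a cylinder, so $\overline Y\cup X_s$ is bordant to $X_t$. Hence
\[
\Psi(t)=\cS(X_s)\cS(\overline Y)\kappa_t=\Psi(s).
\]

Thus $\Psi$ is constant. For $t\gg0$ it equals $\kappa_{A'}$. For $t\ll0$, the cobordism $X_t=N\sqcup A'$ is bordant to $M\sqcup A'$ and hence to $A$. So $\Psi(t)=\kappa_A$.
\end{proof}

\section{Decompositions into Essential Round Handles}\label{s:round}

This section proves the following criterion.

\begin{thm}\label{criterion}
Let $M$ be a closed, connected $\mathsf B$-manifold of dimension $n\ge7$ with $2$-connected structure map and $\chi(M)=0$. If $M$ is $\mathsf B$-bordant to a manifold with a positive pair, then $M$ has an essential positive pair.
\end{thm}

We describe three ways of extending an essential positive pair in Section~\ref{ss:moves}, and assemble them in Section~\ref{ss:assemble}.

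\subsection{Creating and Killing Loops}\label{ss:moves}

Attaching a trivial $j$-handle to $X$ gives $X\bs e_j$. Cutting $S^1$ into two arcs $J_1,J_2$ splits a round $a$-handle into an $a$-handle over $J_1$ and an $(a+1)$-handle over $J_2$; see \cite{As75}.

The levels next to an essential round handle have nonzero first Betti number. We therefore always keep one spare loop.

\begin{defn}
Let $X$ be a compact, connected, oriented $n$-manifold with connected boundary, and let $\kappa\in\cP(\partial X)$. We call $(X,\kappa)$ \emph{good} if the cobordism $X\bs e_1\colon\varnothing\leadsto\partial(X\bs e_1)$ has an essential positive pair ending at $\kappa\cs\kappa_{e_1}$.
\end{defn}

The pair $(D^n,\kappa_{D^n})$ is good: take the flat metric and the function $|y|^2$ on $S^1\times D^{n-1}$. For a framed circle $\gamma$ in a boundary, $h_\gamma$ denotes the $2$-handle attached along it. We use the same symbol for a handle and its trace inside $\cS$.

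\begin{lem}\label{kill}
Suppose that $X\colon\varnothing\leadsto\partial X$ is as above and itself has an essential positive pair ending at $\kappa$. Let $\gamma\subset\partial X$ be a framed circle that is nonzero in $H_1(\partial X;\R)$. Then $(X\cup h_\gamma,\cS(h_\gamma)\kappa)$ is good.
\end{lem}

\begin{proof}
Let $\gamma\times D^{n-2}$ be the tubular neighborhood given by the framing. Attach an orientable $(n-1)$-dimensional $1$-handle $G=D^1\times D^{n-2}$ to $D^{n-2}$, and put $R_1=\gamma\times G$. This is a round $1$-handle attached along two parallel copies of $\gamma$. It is essential because $[\gamma]\ne0$.

In the surgered copy of $D^{n-2}$, choose a framed circle $\gamma'$ that runs once over $G$. Attach
\[
R_2=D^2\times\gamma'\times D^{n-3}\quad\text{along}\quad\gamma\times\gamma'\times D^{n-3},
\]
identifying $\partial D^2$ with $\gamma$. This is a round $2$-handle with circle factor $\gamma'$. The cohomology class dual to the hypersurface $\gamma\times\{0\}\times S^{n-3}\subset\partial R_1$ takes the value $1$ on $\gamma'$ and $0$ on $\gamma$. So $R_2$ is essential. By Proposition~\ref{cross}, the essential positive pair extends over $R_1$ and $R_2$.

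Now split $R_1$ into a $1$-handle and a $2$-handle. Split $R_2$ into a $2$-handle and a $3$-handle, taking the first arc of $\gamma'$ away from $G$. Then the $2$-handle of $R_2$ is $h_\gamma$, and it is disjoint from $R_1$. The belt sphere of the $2$-handle of $R_1$ is $\{\mathrm{pt}\}\times\{0\}\times S^{n-3}$. It meets $\gamma\times\gamma'$, and hence the attaching sphere of the $3$-handle, transversely in one point. So these two handles cancel, and
\[
X\cup R_1\cup R_2\cong(X\cup h_\gamma)\bs e_1
\]
relative to $X$. By Theorem~\ref{frenck}\,(1), the pair ends at $\cS(h_\gamma)\kappa\cs\kappa_{e_1}$.
\end{proof}

For $1\le a\le n-3$, let $R_0^a$ be the product of $S^1$ with a trivial $a$-handle on $D^{n-1}$. It is an essential round $a$-handle on $e_1$, attached along $T_0=S^1\times S^{a-1}$, and
\[
e_1\cup R_0^a=S^1\times S^a\times D^{b},\qquad b=n-1-a.
\]
Let $\gamma_0=S^1\times\{\mathrm{pt}\}\subset\partial e_1$ be disjoint from $R_0^a$, with the product framing. Then $e_1\cup h_{\gamma_0}=D^n$.

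\begin{lem}\label{trivial}
Split $R_0^a=h^a\cup h^{a+1}$. Then $e_1\cup h_{\gamma_0}\cup h^a=e_a$, and $h^{a+1}$ is a trivial handle on it.
\end{lem}

\begin{proof}
The handle $h^a$ is trivial by construction. Write
\[
\partial(e_1\cup h_{\gamma_0})=\partial(D^2\times D^{n-2}),\qquad D^{n-2}\subset\R^a\times\R^{b-1}.
\]
We may take $T_0=S^1\times\{x\in\R^a:|x|=\frac12\}$, framed by the radial direction and the coordinate directions of $\R^{b-1}$. Inside the sphere $\partial(D^2\times D^a)$, it bounds the region $\{|x|\ge\frac12\}\cong D^2\times S^{a-1}$.

After $h^a$ is attached, the attaching sphere $S_0$ of $h^{a+1}$ is obtained from $T_0$ by surgery on $\{\mathrm{pt}\}\times S^{a-1}$. So $S_0$ bounds the union of $D^2\times S^{a-1}$ and an $a$-handle attached along $\{\mathrm{pt}\}\times S^{a-1}$. This union is an embedded disc, and the directions of $\R^{b-1}$ frame it compatibly with $S_0$.
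\end{proof}

Asimov's lemma \cite{As75} combines two independent handles of adjacent indices into a round handle. When the lower handle is trivial, we can lead the round handle around the spare loop, which makes it essential.

\begin{lem}\label{attach}
Let $(X,\kappa)$ be good, and let $h$ be any handle of index $a+1$ on $X$, where $1\le a\le n-4$. Then $\bigl((X\cup h)\bs e_a,\ \cS(h)\kappa\cs\kappa_{e_a}\bigr)$ is good.
\end{lem}

\begin{proof}
Let $S\subset\partial X$ be the framed attaching sphere of $h$. In $\partial(X\bs e_1)$, form the framed connected sum $T=T_0\cs S$ along an arc starting at a point of $T_0$ over $J_2$. Since $a+2<n-1$, we can choose the interior of the arc disjoint from $\gamma_0$, from the attaching region of $h^a$, and from the disc bounded by $S_0$ in Lemma~\ref{trivial}.

Then $T$ is a framed copy of $S^1\times S^{a-1}$ that agrees with $T_0$ over $J_1$. Attach a round $a$-handle $R$ along it. The generator of $H^1(\partial e_1)$ restricts to $[d\theta]$ on $T$, so $R$ is essential and $\gamma_0$ remains nonzero in the real homology of the new boundary. By Proposition~\ref{cross} and Lemma~\ref{kill}, the manifold
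\[
X'=(X\bs e_1)\cup R\cup h_{\gamma_0}
\]
is good, with the class given by the surgery map.

Attach first $h_{\gamma_0}$ and the $a$-handle of $R$, which is $h^a$. This gives $X\bs e_a$. The $(a+1)$-handle of $R$ is attached along $S_0\cs S$. By Lemma~\ref{trivial}, this framed sphere is isotopic to $S$. So $X'\cong(X\cup h)\bs e_a$ relative to $X$, and Theorem~\ref{frenck}\,(1) identifies the class.
\end{proof}

We will build $M$ from both ends. The spare loops of one half must be killed in the other half, where this requires handles of index $n-2$. These are not admissible, so one more construction is needed.

\begin{lem}\label{special}
There is a splitting $S^n=I\cup O$ along a hypersurface, with $O\cong e_1\bs e_2$, such that $(X\bs I,\kappa\cs\kappa_O)$ is good whenever $(X,\kappa)$ is good.
\end{lem}

\begin{proof}
Write $S^1\times S^{n-1}=I_0\cup O_0$, where
\[
I_0=S^1\times S^{n-3}\times D^2=e_1\cup R_0^{n-3},
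\qquad O_0=S^1\times D^{n-2}\times S^1 .
\]
The circle $\gamma_0$ lies in the common boundary. Put $I=I_0\cup h_{\gamma_0}$ and $O=O_0\cup h_{\gamma_0}$. Their union is the result of surgery on $S^1\times S^{n-1}$ along $\gamma_0$, which is $S^n$. By Lemma~\ref{trivial} with $a=1$, we have $O\cong e_1\bs e_2$.

Let $Y\colon\partial X\cs\partial e_1\leadsto\partial X\cs\partial O_0$ be the trace of $R_0^{n-3}$. Then $\overline Y$ is the trace of an essential round $2$-handle. Attaching that handle to $O_0$ gives the complement of $e_1$ in $S^1\times S^{n-1}$. This is a second copy of $S^1\times D^{n-1}$, and it also induces the class of the round product metric on $S^1\times S^{n-2}$. By Theorem~\ref{frenck}\,(1),
\[
\cS(\overline Y)(\kappa\cs\kappa_{O_0})=\kappa\cs\kappa_{e_1}.
\]
Apply Proposition~\ref{cross} to $\overline Y$, reverse the resulting pair, and glue it to the given pair on $X\bs e_1$. We obtain an essential positive pair on $X\bs I_0$ ending at $\kappa\cs\kappa_{O_0}$. Now apply Lemma~\ref{kill} to $\gamma_0$, and note that $\cS(h_{\gamma_0})(\kappa\cs\kappa_{O_0})=\kappa\cs\kappa_O$.
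\end{proof}

\subsection{Proof of Theorem \ref{criterion}}\label{ss:assemble}

\begin{proof}
Choose a handle decomposition of $M$ with one $0$-handle and one $n$-handle. Let $A$ be the union of the handles of index $\le2$, and write $M=A\cup_\Sigma\overline{A'}$. Both $A$ and $A'$ are admissible, and $\kappa_A=\kappa_{A'}$ by Proposition~\ref{match}. Moreover,
\begin{equation}\label{euler}
\chi(A)+(-1)^n\chi(A')=\chi(M)=0.
\end{equation}
The proof has three steps.

\smallskip
{\bf Step 1: Building one half.}
For a vector $t=(t_1,\dots,t_{n-3})$ of nonnegative integers, let $A[t]$ be the boundary connected sum of $A$ with $t_j$ copies of $e_j$ for each $j$. For $1\le j\le n-4$, let $v_j$ be the vector with entries $1$ in positions $j,j+1$ and $0$ elsewhere. The $v_j$ span the lattice of integer vectors with alternating sum zero.

Start with the good pair $(D^n,\kappa_{D^n})$ and apply Lemma~\ref{attach} repeatedly.
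\begin{itemize}
\item For each $1$-handle of $A$, apply it to a trivial $2$-handle. Since $A$ is orientable, the new summand $e_1$ can serve as that $1$-handle.
\item Apply it to each handle of $A$ of index $\ge2$, in order. The extra summands are attached along small discs, away from the later handles.
\item For each $j$, apply it $y_j\ge0$ times to a trivial $(j+1)$-handle.
\end{itemize}
Finally, add the spare summand $e_1$. We find a vector $t^0$ such that, whenever
\begin{equation}\label{cone}
t=t^0+\sum_{j=1}^{n-4}y_jv_j\qquad\text{with integers }y_j\ge0,
\end{equation}
we have $A[t]=X\bs e_1$ with $(X,\kappa_X)$ good. Since $A[t^0]$ is a union of round handles, its Euler characteristic vanishes. Thus $\sum_j(-1)^jt^0_j=-\chi(A)$. All of this applies equally to $A'$.

\smallskip
{\bf Step 2: Matching the numbers of summands.}
We claim that there are integers $m,x_2,\dots,x_{n-3}\ge0$ such that
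\[
t=(m,\ m+x_2,\ x_3,\dots,x_{n-3})
\quad\text{and}\quad
t'=(m,\ m+x_{n-3},\ x_{n-4},\dots,x_2)
\]
satisfy \eqref{cone} for $A$ and for $A'$, respectively.

Take $m=0$ and $x_j\ge0$ with $\sum_j(-1)^jx_j=-\chi(A)$. By \eqref{euler}, the alternating sum of $t'$ is $(-1)^n\chi(A)=-\chi(A')$. So both equations have integer solutions $y_j$ and $y'_j$, possibly negative. Now add $1$ to $m$ and add $(1,2,\dots,2,1)$ to $(x_2,\dots,x_{n-3})$. This adds $\sum_jv_j$ to both $t$ and $t'$, and so raises every $y_j$ and $y_j'$ by one. Repeating this proves the claim.

\smallskip
{\bf Step 3: Gluing.}
Take the connected sum of the splitting $(A,A')$ of $M$, at distinct points of $\Sigma$, with the following splittings of $S^n$:
\begin{itemize}
\item $m$ copies of $(O,I)$ and $m$ copies of $(I,O)$;
\item $x_j$ copies of the standard splitting $(e_j,e_{n-1-j})$, for $2\le j\le n-3$.
\end{itemize}
We obtain a new splitting of $M$. Since $O\cong e_1\bs e_2$, its halves are the boundary connected sums of $A[t]$ and of $A'[t']$ with $m$ copies of $I$. By Steps 1 and 2 and Lemma~\ref{special}, both halves have essential positive pairs.

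The classes at which these pairs end are connected sums, which we compare summand by summand. On $\Sigma$ they are $\kappa_A=\kappa_{A'}$. On each copy of $\partial O=\partial I$ both are $\kappa_O$. On each $S^j\times S^{n-1-j}$ both are the class of the round product metric. So the two classes agree, and the pairs glue to an essential positive pair on $M$.
\end{proof}

\section{Positive Pairs on Generators of Bordism Groups}\label{s:gen}

It remains to find positive pairs in enough bordism classes. We treat fiber bundles in Section~\ref{ss:bundles} and unions of products in Section~\ref{ss:bs}. The main results follow in Section~\ref{ss:proofs}.

\subsection{Fiber Bundles}\label{ss:bundles}

Let $E\to Z$ be a bundle whose fiber is a closed connected psc manifold $P$ and whose structure group acts isometrically. A connection and a metric on $Z$ give a metric on $E$ with fibers scaled by $s>0$. By O'Neill's formula, its scalar curvature is
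\begin{equation}\label{oneill}
s^{-2}k_P+k_Z-s^2|\mathcal A|^2,
\end{equation}
where $|\mathcal A|$ is bounded in terms of the curvature of the connection. For closed $Z$ and small $s$, these metrics define a class $\kappa(Z)\in\cP(E)$ independent of the choices.

\begin{prop}\label{bundle}
If $Z$ is closed, $\dim Z\ge3$ and $\dim E=n\ge7$, then $E$ has a positive pair.
\end{prop}

\begin{proof}
Cut $Z$ into traces $W\colon Z_0\leadsto Z_1$ of single handles $D^a\times D^b$. It suffices to find a positive pair on $E|_W$ from $\kappa(Z_0)$ to $\kappa(Z_1)$. After reversing $W$ if necessary, we have $b\ge2$.

\smallskip
{\bf Case 1: $b\ge3$.}
Take a Morse function on $W$ with one critical point, and a metric for which its Hessian there is close to a projection of rank $b$. By \eqref{gauss}, the scalar curvature of its level sets is bounded below. Pull the function back to $E|_W$. Its Hessians at the critical points lie in $\cC$, and its levels have psc for small $s$ by \eqref{oneill}.

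\smallskip
{\bf Case 2: $b=2$.}
Then $a\ge1$. Trivialize the bundle and the connection over the handle. Put $Q=P\times D^a$ and $T=\partial Q$. The cobordism $E|_W$ is obtained by attaching $Q\times D^2$, and its ends are
\[
E|_{Z_0}=E^\circ\cup(T\times D^2),\qquad E|_{Z_1}=E^\circ\cup(Q\times S^1).
\]
Give $D^a$ a cap metric. Give $E^\circ$ a metric as in \eqref{oneill}, with $s$ small and fixed, ending in a cylinder over the product $T\times S^1$. Since $T$ has psc, we can append a long psc neck along which the circle shrinks slowly to any prescribed small radius $\eps$. Closing up with $T$ times a cap, or with $Q\times S^1$, gives psc metrics in the classes $\kappa(Z_0)$ and $\kappa(Z_1)$.

Isotope the psc metric of $Q$ near an interior point so that it contains a torpedo $D^{n-2}$. Removing this disc leaves a connected psc cobordism $V\colon T\leadsto S^{n-3}$ with cylindrical collars. Choose a Morse function $q$ on this cobordism that is an arclength coordinate on both collars and has no interior local maximum. Each critical point has a direction in which the Hessian is positive. After composing $q$ with a diffeomorphism that stretches these directions, $\Delta q>0$ at all critical points.

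For small $\delta>0$, let $\psi(\tau)=\exp(\delta^{-1}-\tau^{-1})$ for $\tau>0$ and $\psi(\tau)=0$ for $\tau\le0$. Then $\psi(\delta)=1$, and $\psi''\ge\psi'/(2\delta^2)>0$ on $(0,\delta]$. Put $w_t=1-\psi(q-t)$. Where $0\le w_t<1$,
\[
-\Delta w_t\ge\psi'(q-t)\Bigl(\Delta q+\frac{|\nabla q|^2}{2\delta^2}\Bigr)>0
\]
if $\delta$ is small. So Lemma~\ref{thin}\,(2) and Remark~\ref{sweep} apply. Let $t$ increase so that the region $\{0\le w_t<1\}$ travels from the first collar of $V$ to the second, and extend all levels by $E^\circ$. This gives a positive pair on the cobordism obtained by attaching $V\times D^2$. It goes from $\kappa(Z_0)$ to the metric
\[
E^\circ\cup(V\times S^1)\cup(S^{n-3}\times D^2),
\]
where the last piece is a round sphere times a cap.

This metric is the result of Gromov--Lawson surgery on $\kappa(Z_1)$ along the circle $\{0\}\times S^1\subset D^{n-2}\times S^1$. The remaining piece $D^{n-2}\times D^2$ of $E|_W$ is the handle of that surgery, reversed. Proposition~\ref{cross} completes the pair.
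\end{proof}

By a \emph{projective bundle} we mean the total space of a bundle over a closed manifold of one of two kinds. Either the fiber is $\HP^2$ and the group is $\mathrm{PSp}(3)$; or the fiber is $\CP^m$, $m\ge1$, and the group is $\mathrm U(m+1)$ or is generated by complex conjugation. Projective bundles have psc by \eqref{oneill}. The product of one with a closed manifold is again a projective bundle.

\begin{cor}\label{proj}
Every projective bundle of dimension $n\ge7$ has a positive pair.
\end{cor}

\begin{proof}
By Proposition~\ref{bundle}, we may assume that the base has dimension $\le2$. The fiber is then $\HP^2$, or $\CP^m$ with $m\ge3$. Over such a base, the structure group reduces to one that preserves a splitting $V_1\oplus V_2=\mathbb H^2\oplus\mathbb H$ or $\mathbb C^2\oplus\mathbb C^{m-1}$. So $f[v_1:v_2]=|v_1|^2/(|v_1|^2+|v_2|^2)$ is a function on the total space. At its critical points, the Hessian is a nonzero multiple of a projection of rank $\ge4$.

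A regular level in the fiber is the quotient of a product of spheres in $V_1$ and $V_2$, of radii at most $1$, by the unit scalars. By O'Neill's formula it has nonnegative sectional curvature. The planes in $V_1$ orthogonal to the scalar multiples of $v_1$ are horizontal and have curvature at least $1$. Hence all these levels have $k\ge2$. By \eqref{oneill}, the levels in the total space have psc for small $s$.
\end{proof}

\subsection{Unions of Products}\label{ss:bs}

At odd primes we need the structures of Baas--Sullivan theory \cite{Ba73,Fu13}. Let $P_1,P_2,\dots$ be closed manifolds, and put $P_J=\prod_{i\in J}P_i$.

\begin{set}\label{cover}
The closed manifold $N$ is covered by the interiors of finitely many compact codimension-zero submanifolds $C_i$. For each nonempty $J$, a neighborhood $U_J$ of $\bigcap_{i\in J}C_i$ has a product decomposition $P_J\times B_J$. For $i\in J$, we have $U_J\subset U_i$, and this decomposition refines that of $U_i$. Each $C_j\cap U_J$ is a union of fibers $P_J\times\{\mathrm{pt}\}$.
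\end{set}

The collapse in the next proof is modeled on \cite{CG86}.

\begin{prop}\label{union}
In Setting~\ref{cover}, suppose that $\dim N=n\ge7$ and that each $P_i$ is a disjoint union of projective bundles of dimension $\ge4$. Then $N$ has a positive pair.
\end{prop}

\begin{proof}
Suppose first that $\dim B_i\le4$ for some $i$. Then every nonempty intersection $C_i\cap C_j$, $j\ne i$, has a zero-dimensional base, and so is a union of components of $N$. The rest of $C_i$ meets no other $C_j$, so it is also a union of components. Thus $C_i$ is the product of $P_i$ and a closed manifold, and Corollary~\ref{proj} applies to it. Removing such components, we may assume that $\dim B_i\ge5$ for all $i$.

Call a function on $N$ \emph{invariant} if on each $C_i$ it is constant along $P_i$. For $x\in N$ let $J(x)=\{i:x\in C_i\}$. The point $x$ has a neighborhood $P_{J(x)}\times D$, with $D$ a ball, that misses $C_j$ for all $j\notin J(x)$. Compactly supported functions on $D$ give invariant functions on $N$. Using these we obtain:
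\begin{itemize}
\item an invariant partition of unity $\rho_i$, with $\rho_i$ supported in the interior of $C_i$;
\item a metric $g_0$ that on each $C_i$ is the product of a fixed psc metric $g_{P_i}$ and a metric on the base;
\item an invariant function $f$ whose critical set consists of finitely many fibers $P_{J(x)}\times\{\mathrm{pt}\}$, all disjoint from $\bigcup_i\partial C_i$.
\end{itemize}
For the last item, apply transversality in the balls $D$ and Baire's theorem in the space of invariant functions. At each critical point $x$ of a generic $f$, the point is off the hypersurfaces $\partial C_i$ and the induced function on $B_{J(x)}$ is nondegenerate. Finiteness follows from compactness.

For each critical fiber choose $i\in J=J(x)$. Modify the partition of unity invariantly so that $\rho_i=1$ on a small neighborhood $P_J\times D$. The manifold $P_{J\setminus\{i\}}\times D$ has dimension $\ge5$. On a compact subset of it, perturb $f$ to a Morse function. Each critical point has index or coindex $\ge3$, so we can change $g_0$ on this factor to make each Hessian close, up to sign, to a projection of rank $\ge3$.

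Now put
\[
g_\tau=g_0+\sum_i(e^{-2\tau\rho_i}-1)\,g_{P_i}.
\]
In the chosen neighborhoods, the Hessians at critical points lie in $\pm\cC$. The levels there are products of $(P_i,e^{-2\tau}g_{P_i})$ and hypersurfaces whose scalar curvature is bounded below, by \eqref{gauss}. Elsewhere, off the sets $\partial C_i$, the levels are locally warped products with fibers $P_i$ and warping functions $e^{-\tau\rho_i}$. If there are $l$ sets $C_i$, some $\rho_i$ is at least $1/l$ at each point. The warped product formula therefore gives
\[
k\ge c\,e^{2\tau/l}-C(1+\tau^2)
\]
on all levels, with $c,C>0$ independent of $\tau\ge0$. By continuity this also holds on the sets $\partial C_i$. So $(g_\tau,f)$ is positive for large $\tau$.
\end{proof}

\subsection{Proof of the Main Results}\label{ss:proofs}

We collect the bordism theory behind the Stolz--Jung theorem; compare \cite{RS01}.

\begin{prop}\label{kernel}
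Let $\xi$ lie in the kernel of $\Omega_n^{\Spin}(B\pi)\to ko_n(B\pi)$, or in the kernel of $\Omega_n^{\SO}(B\pi)\to H_n(B\pi;\Z)$.
\begin{enumerate}
\item For some $r$, the class $2^r\xi$ is represented by a manifold as in Setting~\ref{cover}, in which each $P_i$ is a disjoint union of projective bundles of dimension $\ge4$.
\item An odd multiple of $\xi$ is represented by a disjoint union of projective bundles.
\end{enumerate}
\end{prop}

\begin{proof}
(1) After inverting $2$, the kernels of $\Omega_*^{\Spin}\to ko_*$ and $\Omega_*^{\SO}\to\Z$ are generated by regular sequences $P_i$ of polynomial generators, in dimensions divisible by $4$. In the spin case these can be taken to be $\HP^2$-bundles \cite[\S4]{KS93}. In the oriented case they can be taken to be unions of complex projective spaces and Milnor hypersurfaces, which are projective bundles. F\"uhring \cite{Fu13} shows that, after inverting $2$, the kernel for any space is represented by manifolds covered by compatible products with the $P_i$. Adding collars gives Setting~\ref{cover}.

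(2) The spin case is Stolz's theorem \cite{St94}. We recall the argument in the oriented case. Localize at $2$ and filter by the skeleta of $B\pi$. It suffices to realize generators of $H_p(B\pi;\Omega_q^{\SO})$, where $p+q=n$ and $q>0$, by projective bundles mapping to the $p$-skeleton.

Modulo torsion, $\Omega_q^{\SO}$ is generated by products of complex projective spaces and Milnor hypersurfaces. At the prime $2$, all integral homology classes are represented by oriented manifolds. So products account for the free summands of $\Omega_q^{\SO}$.

By Wall \cite{Wa60}, the torsion of $\Omega_q^{\SO}$ has exponent $2$. It is generated by the fibers $P$ of certain bundles $Q\to S^1$ with orientation-reversing monodromy, where $Q$ is a product having a mapping torus of a Dold manifold as a factor. In particular, $Q\to S^1$ factors through the projection of a $\CP^m$-bundle whose group is generated by conjugation. Since $M\SO$ is $2$-locally a wedge of Eilenberg--Mac\,Lane spectra, every class in $H_p(B\pi;\Z/2)$ is represented by a closed manifold $S$ whose first Stiefel--Whitney class is induced by a map $S\to S^1$. The fiber product $S\times_{S^1}Q$ is an orientable projective bundle, and it realizes $[S]\otimes[P]$.
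\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Take $\mathsf B=B\Spin\times B\pi$ in case (1) and $\mathsf B=B\SO\times B\pi$ in case (2). Then $M\to\mathsf B$ is $2$-connected. The $\mathsf B$-bordism classes of $n$-manifolds with a positive pair form a subgroup. By Corollary~\ref{proj} and Propositions~\ref{union} and~\ref{kernel}, this subgroup contains $2^r[M]$ and an odd multiple of $[M]$. So it contains $[M]$. Now apply Theorem~\ref{criterion} and Proposition~\ref{tilt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A hyperplane field forces $\chi(M)=0$. So Theorem~\ref{known} shows that (1) implies (2), and that (2) is equivalent to (3). Assume (3). For trivial $\pi$, the class in $ko_n(B\pi)=KO_n$ is $\alpha(M)$, and $H_n(B\pi;\Z)=0$. By the preceding proof, $M$ has an essential positive pair. Proposition~\ref{tilt} gives (1) and the last assertion.
\end{proof}

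\begin{proof}[Proof of Corollary~\ref{converse}]
In case (1), the index of $M$ in $KO_n(C_r^*\pi)$ vanishes by Rosenberg's theorem (see \cite{RS01}, also for the listed groups). So $u_*[M]=0$. In case (2), $u_*[M]$ vanishes in $H_n(B\pi;\mathbb Q)$, as it does for every closed oriented psc manifold by \cite[Thm.~1.1]{OAI26}. Hence it vanishes integrally. In both cases Theorem~\ref{general} applies if $\chi(M)=0$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{ident}}\label{app}

By Lemma~\ref{open}, we may assume that $f$ is Morse with distinct critical values. Each Hessian has at least three positive eigenvalues, so $Y$ is admissible. The levels between critical values give isotopies. Hence we may assume that there is a single critical point, with value $0$, index $a$ and coindex $b\ge3$. By Theorem~\ref{frenck}\,(1), we are free to replace the pair by another one that agrees with it near $\partial Y$.

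\smallskip
{\bf Step 1: A normal form.}
We claim that, for any small $\eps>0$, we can arrange
\begin{equation}\label{normal}
g=dx^2+dy^2,\qquad f=|y|^2-\eps^2|x|^2
\end{equation}
near the critical point, in coordinates $z=(x,y)\in\R^a\times\R^b$.

In normal coordinates diagonalizing the Hessian $B_0$, we have $g=dz^2+O(|z|^2)$ and $f=\frac12B_0(z,z)+O(|z|^3)$. Cut off both error terms inside a ball of radius $\rho$. As $\rho\to0$, the curvature stays bounded, the Hessian on the ball tends uniformly to $B_0$, and $|df|$ stays comparable to $|z|$. By \eqref{gauss}, the pair remains positive for small $\rho$. So we may assume that $g$ is Euclidean and $f$ is quadratic near $0$.

Let $B_s$, $0\le s\le1$, be the segment from $B_0$ to $B_1=2(dy^2-\eps^2dx^2)$. It consists of nondegenerate diagonal forms in $\cC$. As in \cite{BH22}, use a logarithmic cutoff $\phi$ with values in $[0,1]$ and small support, equal to $1$ near $0$, such that $|z||\nabla\phi|+|z|^2|\nabla^2\phi|\le\eta$. Replace $f$ by $\frac12B_{\phi(z)}(z,z)$. Its gradient is $B_{\phi(z)}z+O(\eta|z|)$ and its Hessian is $B_{\phi(z)}+O(\eta)$. For small $\eta$, there is no new critical point and the Hessian lies in $\cC$. Since $g$ is flat here, \eqref{gauss} shows that the pair is positive. This proves the claim.

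\smallskip
{\bf Step 2: Deforming the nearby levels.}
If $a=0$, the level acquires a round sphere and we are done. Let $a\ge1$. After scaling $g$ and $f$, we may assume that \eqref{normal} holds on the box $\{|x|\le4,\ |y|\le1\}$.

Use Setting~\ref{model}. Fix a smooth function $\mu(r)$ that vanishes for $r\le2$, is positive for $r>2$ and equals $r^2$ for $r\ge3$. Fix a cutoff $\zeta(r)\ge0$ that equals $1$ for $r\le\frac52$ and $0$ for $r\ge3$. For $s,\delta,\eta\in[0,1]$, put
\[
v_+=\mu+\eta\zeta,\qquad v_-=\mu+\eta\zeta w_0,\qquad
w^\pm_s=(1-s)(r^2\pm\delta)+s\,v_\pm .
\]
The functions $w_s^\pm$ form a compact family on the Euclidean ball $\{r\le4\}$, independent of $\eps$. We take $\eps$ in Step 1 so small that Lemma~\ref{thin}\,(1) applies to this family and $\eps^2w_s^\pm<1$.

Now let $\delta,\eta>0$ be small. The function $w_s^+$ is positive. The function $w_s^-$ is negative at $0$, has positive derivative on $(0,1]$, and is positive for $r>1$. So all $Z_\eps(w_s^\pm)$ are smooth and have psc. For $r\ge3$ they coincide with the levels $f=\pm(1-s)\eps^2\delta$, and we continue them by these levels outside the box. This gives psc isotopies from the levels $f=\pm\eps^2\delta$ to two closed manifolds $L_\pm$. These agree except over $\{r\le\frac32\}$. Over $\{r\le2\}$,
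\[
L_-=Z_{\eps\sqrt\eta}(w_0),\qquad L_+=Z_{\eps\sqrt\eta}(1).
\]

Finally, deform the Euclidean metric on $\{r\le2\}$ linearly to $h$. For small $\eta$, Lemma~\ref{thin}\,(1) shows that both manifolds keep psc. By Setting~\ref{model}, $L_-$ now contains a round $S^{a-1}$ times a torpedo, and $L_+$ is obtained by replacing this piece with a cap times a round $S^{b-1}$. This is the definition of the surgery map for the handle of the critical point. \qed

\end{document}
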